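# Small-set expansion for origami graphs and Teichmüller curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** McMullen conjectured that the $\mathrm{SL}(2,\mathbb Z)$-orbit graphs of origamis in $\mathcal H(2)$ are expanders. We prove this up to a bounded number of eigenvalues, both in $\mathcal H(2)$ and in the Prym loci of $\mathcal H(4)$ and $\mathcal H(6)$. Every vertex set below a fixed density expands, each graph splits into boundedly many expanders, and the diameter is logarithmic. All Teichmüller curves in these loci have boundedly many small eigenvalues and gonality comparable to their area. We also prove unconditionally, in every stratum, that the genera of the orbit graphs and of the arithmetic Teichmüller curves grow linearly with the size of the orbit.

## 1. Introduction

An origami of genus $g\ge2$ is *reduced* if its relative periods generate $\mathbb Z^2$. Primitive origamis are reduced. Let $V$ be an $\mathrm{SL}(2,\mathbb Z)$-orbit of reduced $n$-square origamis. A finite generating set of $\mathrm{SL}(2,\mathbb Z)$ makes $V$ the vertex set of a connected Schreier graph $\mathcal G$. The usual choices are $\{T,S\}$ and $\{R,U\}$, where
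$$T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad S=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad R=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad U=\begin{pmatrix}0&1\\-1&1\end{pmatrix}.$$
Write $\chi(\mathcal G)$ for the largest Euler characteristic of a closed orientable surface in which $\mathcal G$ embeds.

For $g=2,3,4$, let $\mathcal P_g$ be the locus of $(X,\omega)\in\mathcal H(2g-2)$ that have a holomorphic involution $\iota$ with $\iota^*\omega=-\omega$ and with $X/\iota$ of genus $g-2$. Thus $\mathcal P_2=\mathcal H(2)$, and $\mathcal P_3,\mathcal P_4$ are the Prym loci in $\mathcal H(4),\mathcal H(6)$.

### Previous results

The orbits in these loci were classified by Hubert–Lelièvre [HL], McMullen [Mc2] and Lanneau–Nguyen [LN]. They have size $\asymp n^3$. McMullen conjectured that the graphs in $\mathcal H(2)$ are expanders. The strongest evidence I know of is due to Jeffreys and Matheus.

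* The graphs in $\mathcal H(2)$ are eventually non-planar [JM1].
* In the three loci, the diameter is $O(|V|^{2/3}\log|V|)$ [JM2]. They note that the conjecture would give $O(\log n)$.
* In the three loci, $|\chi(\mathcal G)|\to\infty$ for both generating sets above. This is the main theorem of [JM3], and its proof gives $|\chi(\mathcal G)|\gg|V|$.

Outside these loci, [JM3] proves $|\chi(\mathcal G)|\to\infty$ only under conjectures on the classification or size of orbits. Those results cover strata with at most two zeros, and in general hold along a density-one set of $n$. Growth of the genus of the Teichmüller curves in $\mathcal P_g$ is due to Mukamel [Mu], Torres-Teigell–Zachhuber [TZ] and [JM3].

### New results

Let $\partial E$ denote the set of edges leaving $E\subset V$.

**Theorem 1.** *Fix a finite generating set of $\mathrm{SL}(2,\mathbb Z)$. There are $c>0$ and $k\in\mathbb N$ such that the following hold for every orbit $V$ of reduced $n$-square origamis in $\mathcal P_2$, $\mathcal P_3$ or $\mathcal P_4$.*

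1. *Every $E\subset V$ with $|E|\le c|V|$ satisfies $|\partial E|\ge c|E|$.*
2. *The Laplacian of $\mathcal G$ has at most $k$ eigenvalues in $[0,c]$, counted with multiplicity.*
3. *$V$ can be partitioned into at most $k$ sets, each inducing a subgraph with Cheeger constant at least $c$.*
4. $\operatorname{diam}\mathcal G\asymp\log n$.

By (3), $\mathcal G$ contains an expander on $\gg n^3$ vertices. The separator theorem [GHT] then gives $|\chi(\mathcal G)|\gg n^3$. So Theorem 1 contains the main theorem of [JM3], for every generating set. Part (4) is the optimal diameter bound that the conjecture predicts.

McMullen's conjecture is statement (2) with $k=1$, and **I do not prove it**. What remains is to exclude sparse cuts both of whose sides contain a fixed positive proportion of $V$.

Theorem 1 follows from an inequality that also covers the non-arithmetic curves. Hyperbolic metrics have curvature $-1$, and $|W|$ denotes area.

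**Theorem 2.** *There is an absolute constant $C$ such that, for every Teichmüller curve $W$ generated by a surface in $\mathcal P_2$, $\mathcal P_3$ or $\mathcal P_4$, and every real function $f$ with $f,\nabla f\in L^2(W)$,*
$$\|f\|_2^2\le C\|\nabla f\|_2^2+\frac{C}{|W|}\|f\|_1^2.\tag{1}$$
*Consequently, there are absolute constants $c>0$ and $k$ such that $W$ has at most $k$ Laplace eigenvalues in $[0,c]$. Moreover, the gonality of $W$ is $\asymp|W|$.*

Our last theorem removes the conjectural hypotheses, the restriction on zeros and the density-one condition from the genus results of [JM3].

**Theorem 3.** *For each $g\ge2$ there is $\delta>0$ with the following property. Let $V$ be any orbit of reduced $n$-square origamis of genus $g$. Let $W$ be its Teichmüller curve and put $\bar V=V/\{\pm I\}$. Then $|\bar V|\gg n^\delta$ and, as $n\to\infty$,*
$$\operatorname{genus}(W)=\tfrac1{12}|\bar V|\,\bigl(1+O(n^{-\delta})\bigr),$$
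$$-\chi(\mathcal G_{T,S})\ge\bigl(\tfrac13-O(n^{-\delta})\bigr)|V|,\qquad -\chi(\mathcal G_{R,U})\ge\bigl(\tfrac16-o(1)\bigr)|\bar V|.$$
*The implied constants and rates depend only on $g$.*

### The method

A curve $W$ in $\mathcal P_g$ lifts to the graph of a holomorphic map $\phi:\mathbb H\to\mathbb H$, and maps to a congruence quotient $Y$ of $\mathbb H^2$. This is the modular embedding of [Mc1, Mc3, MZ].

We thicken a function of small energy on $W$ in the second variable. The resulting function on $Y$ has energy in the first variable about $\frac14\cdot\frac1{2g-1}\le\frac1{12}$. Here $\frac14$ is the bottom of the spectrum of $\mathbb H$, and $\frac1{2g-1}$ is the mean square of the hyperbolic derivative of $\phi$. This energy is below Selberg's bound $\frac3{16}$, so the function cannot be concentrated on a small set.

## 2. Geometry of the three loci

Fix $g\in\{2,3,4\}$ and put $m=2g-1$. Let $\mathcal P$ be the unit-area part of $\mathcal P_g$. It is closed in the stratum and $\mathrm{SL}(2,\mathbb R)$-invariant. Let $(X,\omega)\in\mathcal P$, and let $p$ be the zero of $\omega$.

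There is no non-trivial translation automorphism of $(X,\omega)$, since it would define a cyclic cover branched over exactly one point. So affine automorphisms are determined by their derivatives, and they commute with $\iota$.

### The period map

Let $H\subset H^1(X,\mathbb R)$ be the $(-1)$-eigenspace of $\iota$. It is symplectic of dimension four. Write $H=P\oplus Q$, where $P$ is spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, and $Q$ is its symplectic complement. A subscript $\mathbb Z$ denotes intersection with $H^1(X,\mathbb Z)$.

For $z\in\mathbb H$, the form $\omega_z=\operatorname{Re}\omega+z\operatorname{Im}\omega$ defines a Riemann surface $X_z$. These surfaces form a holomorphic family, the Teichmüller disc. We regard $\mathrm{SO}(2)$-invariant functions on $\mathcal P$ as functions of $z$ by evaluating them at $(X_z,\omega_z/\sqrt{\operatorname{Im}z})$.

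The anti-invariant holomorphic forms on $X_z$ orthogonal to $\omega_z$ make up a line in $Q\otimes\mathbb C$. In a symplectic basis $q_1,q_2$ of $Q$, this line is spanned by
$$\eta_z=q_1+\phi(z)q_2,\qquad \|\eta_z\|^2=\tfrac i2\int\eta_z\wedge\bar\eta_z=\operatorname{Im}\phi(z),$$
where $\phi:\mathbb H\to\mathbb H$ is holomorphic. Put
$$\beta(z)=\left(\frac{|\phi'(z)|\operatorname{Im}z}{\operatorname{Im}\phi(z)}\right)^2.$$
The Schwarz lemma gives $0\le\beta\le1$.

### A potential for $\beta$

Choose a coordinate $\zeta$ at $p$ with $\omega=d(\zeta^m)$. Define the Bergman kernel at $p$ by
$$K(X,\omega)=\sum_i\left|\frac{\alpha_i}{d\zeta}(p)\right|^2,$$
where $(\alpha_i)$ is an orthonormal basis of the holomorphic one-forms. The function $K$ is continuous and $\mathrm{SO}(2)$-invariant. It is positive because the canonical system has no base points.

Let $\ell$ be the length of the shortest saddle connection, and let $\Delta=y^2(\partial_x^2+\partial_y^2)$.

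**Lemma 4.** *On every Teichmüller disc in $\mathcal P$,*
$$\Delta\log K=\beta-\frac1m,\qquad K\le\pi^{-1}(\ell/2)^{-2/m}.$$

*Proof.* The form $\omega_z$ vanishes at $p$. So does every $\iota$-invariant form, because $\iota$ fixes $p$. Hence only $\eta_z$ contributes to $K$.

Locally in $z$, choose coordinates $\zeta_z$ depending holomorphically on $z$, with $\omega_z=d(\zeta_z^m)$. Put $\nu(z)=(\eta_z/d\zeta_z)(p)$. Rescaling to unit area gives
$$K=\frac{|\nu(z)|^2(\operatorname{Im}z)^{1/m}}{\operatorname{Im}\phi(z)}.$$
The function $\nu$ is holomorphic, and it does not vanish because $K>0$. The identity now follows from $\Delta\log\operatorname{Im}z=-1$ and $\Delta\log\operatorname{Im}\phi=-\beta$.

For the bound, apply the mean value inequality to $\eta_z/\|\eta_z\|$ on the embedded disc $|\zeta|^m<\ell/2$. ∎

This identity is a pointwise form of the known values $1/3$, $1/5$, $1/7$ of the Lyapunov exponent of $Q$ [Ba, Mö].

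### Cylinders

For a cylinder with core curve $c$, let $\hat c\in H_{\mathbb Z}$ be the Poincaré dual of $c-\iota_*c$. In a periodic direction, choose core curves $c_1,\dots,c_j$ representing the $\iota$-orbits of cylinders.

A saddle connection crossing the $i$th cylinder is a closed curve, because there is only one zero. It pairs non-trivially with $\hat c_i$ and trivially with the other $\hat c_l$. Therefore
$$\hat c_1,\dots,\hat c_j\ \text{ are linearly independent.}\tag{2}$$
They span an isotropic subspace of $H$, so $j\le2$.

The next bound is well known. We include a proof for completeness.

**Lemma 5.** *There are $O(n^3)$ reduced $n$-square origamis in $\mathcal P_g$.*

*Proof.* Fix one of the finitely many horizontal cylinder diagrams with involution. An origami is determined by the lengths of its horizontal saddle connections, together with the heights $h_i$ and twists $t_i\in\mathbb Z/w_i$ for $i\le j$. Here the $w_i$ are the widths.

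The vector of lengths lies in the image of $H$ under evaluation on the horizontal saddle connections. This evaluation kills each $\hat c_i$, so the image has dimension at most $4-j$. By (2), the widths are independent linear forms on it.

If $j=1$, the count is therefore at most $\sum_{w\mid n}w^2\cdot w=O(n^3)$. If $j=2$, the widths determine the lengths, and $n=e_1h_1w_1+e_2h_2w_2$ with fixed $e_i\in\{1,2\}$. Writing $\sigma$ for the sum of divisors, the count is at most
$$\sum_{0<a<n}\sigma(a)\sigma(n-a)\le\sum_{a\le n}\sigma(a)^2=O(n^3).\qquad∎$$

**Lemma 6.** *The map $\phi$ is non-constant on every Teichmüller disc in $\mathcal P$.*

*Proof.* Suppose $\phi$ is constant. Then the Hodge norm on $Q$ does not depend on $z$. Take any cylinder and contract its direction. Its modulus tends to infinity, so the Hodge norm of $\hat c$ tends to zero. Since $P$ and $Q$ are Hodge-orthogonal, this forces $\hat c\in P$.

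There are cylinders in two different directions [Ma], so $P$ is rational. After a linear change we may assume that $(X,\omega)$ is an origami. Classes $\hat c\in P$ of parallel cylinders are proportional. By (2), every rational direction therefore has exactly one $\iota$-orbit of cylinders.

Some horizontal saddle connection $s$ lies on both the top and the bottom of a single horizontal cylinder. Otherwise there would be two cylinders, with the top of each glued to the bottom of the other, and this would produce at least two zeros.

The two copies of $s$ span a parallelogram, which closes up to a cylinder in a transverse rational direction. The closure of this cylinder and its image under $\iota$ miss the interior of every horizontal saddle connection other than $s$ and $\iota s$. There are $2g-1\ge3$ horizontal saddle connections. So the transverse direction has a second orbit of cylinders, a contradiction. ∎

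## 3. Functions of small energy

A *small-energy sequence* consists of Teichmüller curves $W_j$ in $\mathcal P$ and real, compactly supported Lipschitz functions $f_j$ on $W_j$, with
$$\|f_j\|_2=1,\qquad\|\nabla f_j\|_2\to0.$$

**Proposition 7.** *Every small-energy sequence satisfies*
$$0<\liminf\int_{W_j}\beta f_j^2\le\limsup\int_{W_j}\beta f_j^2\le\frac1m.$$

We use the Eskin–Masur recurrence function [EM], in the form given by [EMM, Proposition 2.13] for the empty submanifold. There are $\tau,b>0$ and an $\mathrm{SO}(2)$-invariant function $u:\mathcal P\to[1,\infty)$, with relatively compact sublevel sets, such that
$$Au\le\tfrac12u+b.\tag{3}$$
Here $A$ is the average over the circle of radius $\tau$ in the Teichmüller disc.

*Proof. Step 1: averaging.* The geodesic flow $g_t$ preserves the measure on the unit tangent bundle of $W$, so $\|f\circ g_t-f\|_2\le t\|\nabla f\|_2$. Let $M$ be a radial probability average of radius at most $r$. Then $M$ is symmetric, and for $\|f\|_2=1$ we obtain
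$$\langle Af,f\rangle\ge1-\tau\|\nabla f\|_2,\qquad\left|\int f^2(M\beta-\beta)\right|\le2r\|\nabla f\|_2.\tag{4}$$

*Step 2: no escape of mass.* Let $L>0$ and $v=u+L$. Integrate the inequality
$$2f(x)f(y)\le f(x)^2\frac{v(y)}{v(x)}+f(y)^2\frac{v(x)}{v(y)}$$
against the symmetric kernel of $A$. With (3), this gives
$$\langle Af,f\rangle\le\int f^2\frac{Av}{v}\le1+\frac bL-\int f^2\frac{u}{2(u+L)}.$$
The last weight is at least $1/4$ where $u>L$. By (4),
$$\limsup\int_{\{u>L\}}f_j^2\le\frac{4b}{L}.\tag{5}$$

*Step 3: the lower bound.* Green's formula reads $Ah-h=c_\tau B\Delta h$. Here $c_\tau>0$, and $B$ is a radial probability average with positive density on the open disc of radius $\tau$. By Lemma 4,
$$B\beta=\frac1m+\frac{A\log K-\log K}{c_\tau}.\tag{6}$$
So $B\beta$ is continuous on $\mathcal P$. It is positive by Lemma 6, and hence bounded away from zero on $\{u\le8b\}$. Now apply (5) with $L=8b$, and (4) with $M=B$.

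*Step 4: the upper bound.* If $u(x)>4b$, then (3) provides a point at distance $\tau$ from $x$ where $u\le\frac34u(x)$. So $O(1+\log u(x))$ such steps lead into $\{u\le4b\}$, where $\ell$ is bounded below. Each step changes $\log\ell$ by at most $\tau/2$. Lemma 4 therefore gives a constant $C_0$ with
$$\log K\le C_0(1+\log u).$$

On $\{u\le L\}$ we have $A^Nu\le L+2b$ for all $N$. By Jensen's inequality, $A^N\log K$ is bounded above there, uniformly in $N$. The function $-\log K$ is also bounded there, by compactness.

Put $M_N=\frac1N\sum_{i=0}^{N-1}A^iB$. Summing (6) gives
$$M_N\beta=\frac1m+\frac{A^N\log K-\log K}{Nc_\tau}\le\frac1m+\frac{C_L}{N}\qquad\text{on }\{u\le L\}.$$
Also $M_N\beta\le1$ everywhere. By (4) and (5),
$$\limsup\int\beta f_j^2\le\frac1m+\frac{C_L}N+\frac{4b}L.$$
Let $N\to\infty$, and then let $L\to\infty$. ∎

## 4. Proof of inequality (1)

### The ambient surface

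Suppose that $(X,\omega)$ generates a Teichmüller curve $W$. The group $\mathrm{SL}(P)\times\mathrm{SL}(Q)$ acts on the pairs of lines $(\mathbb C\omega_z,\mathbb C(q_1+wq_2))$, and so on the points $(z,w)\in\mathbb H^2$. Let $\Lambda\subset\mathrm{PSL}(2,\mathbb R)^2$ be the image of the stabiliser of $H_{\mathbb Z}$, and put $Y=\Lambda\backslash\mathbb H^2$.

The affine group gives a subgroup $\Gamma\subset\Lambda$ that preserves the graph of $\phi$. It acts faithfully on the first factor, and $W=\Gamma\backslash\mathbb H$.

Let $\Pi$ be the orthogonal projection of $L^2(Y)$ onto the functions independent of $z$. We now define a number $v(W)$ and check that
$$|W|\ll v(W),\tag{7}$$
and that every compactly supported Lipschitz function $F$ on $Y$ satisfies
$$\int_Y|\nabla_zF|^2\ge\frac3{16}\|F-\Pi F\|_2^2.\tag{8}$$
Since $\dim H=4$, the trace field of $W$ has degree one or two.

**Quadratic trace field.** By [Mc1, Mc3], $W$ is a component of a Weierstrass or Prym curve of non-square discriminant $D$. The space $Y$ is the corresponding Hilbert modular surface, with polarisation of type $(1,2)$ when $g=3$. Put $v(W)=\operatorname{vol}(Y)$.

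Bainbridge [Ba] and Möller [Mö] computed the orbifold Euler characteristics. Their formulas bound $|\chi(W)|/\chi(Y)$ by $9/2$, $5/2$ and $7$ for $g=2,3,4$ respectively. Gauss–Bonnet then gives (7).

The group $\Lambda$ comes from a congruence subgroup of $\mathrm{SL}_2(\mathbb Q(\sqrt D))$, and $\Pi F$ is the mean of $F$. On the cuspidal spectrum, (8) is the Gelbart–Jacquet bound at the first real place [GJ]; see also the introduction of [KS]. The continuous spectrum satisfies the stronger bound $1/4$, and the residual spectrum consists of the constants.

**Rational trace field.** By [GuJ], we may take $(X,\omega)$ to be a rescaled reduced $n$-square origami. Put $v(W)=n^3$. Its orbit $V$ satisfies $|W|=\frac\pi3|V|$, so Lemma 5 gives (7).

Choose $q_1,q_2$ proportional to a basis of $Q_{\mathbb Z}$. Then $\Lambda\subset\mathrm{PSL}(2,\mathbb Z)^2$. Let $\Lambda_1$ be the kernel and $\Lambda_2$ the image of its second projection. With $n'=n/\gcd(n,2)$, we claim that
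$$\bar\Gamma(n)\subset\Lambda_1\subset\bar\Gamma(n'),\tag{9}$$
where $\bar\Gamma(\cdot)$ denotes the image in $\mathrm{PSL}(2,\mathbb Z)$ of a principal congruence subgroup.

The origami is reduced and has one zero, so its forms $dx,dy$ are a basis of $P_{\mathbb Z}$. Their intersection number is $n$. Let $\pi_P$ be the symplectic projection onto $P$. Unimodularity gives $\pi_PH^1(X,\mathbb Z)=\frac1nP_{\mathbb Z}$. Since $\pi_P(a-\iota^*a)=2\pi_Pa$, we get
$$P_{\mathbb Z}+\tfrac2nP_{\mathbb Z}\subset\pi_PH_{\mathbb Z}\subset\tfrac1nP_{\mathbb Z}.$$
A pair $(\gamma,I)$ preserves $H_{\mathbb Z}$ exactly when $(\gamma-I)\pi_PH_{\mathbb Z}\subset P_{\mathbb Z}$. Every element of $\Lambda_1$ is represented by such a pair, because $(-I,-I)$ preserves $H_{\mathbb Z}$. This proves (9).

Thus $Y$ fibres over $\Lambda_2\backslash\mathbb H$. Its generic fibre is the congruence modular curve $Z=\Lambda_1\backslash\mathbb H$, and $|Z|\gg n^3$. The projection $\Pi$ is the average over the fibres. Selberg's $3/16$ theorem [Se], applied on each fibre, gives (8).

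### The cusp of the second factor

In the rational case we need one more estimate. Define a function on $W$ by
$$\rho(z)=\max_{\gamma\in\mathrm{PSL}(2,\mathbb Z)}\operatorname{Im}\gamma\phi(z).$$
By the Schwarz lemma, $\log\rho$ is 1-Lipschitz.

**Lemma 8.** *There is $C_1$ such that, for all $W$ with rational trace field, all compactly supported Lipschitz $f$, and all $L>2$,*
$$\|f1_{\{\rho>L\}}\|_2\le C_1\left(\|\nabla f\|_2+\frac{\|f\|_2}{\log(L/2)}\right).$$

*Proof.* On $\{\rho>1\}$, the function $\rho$ is locally $\operatorname{Im}\gamma\phi$ for a fixed $\gamma$. So $\Delta\sqrt\rho=-\frac14\beta\sqrt\rho$ there. For Lipschitz $h$ with compact support in this set, integration by parts gives
$$\int|\nabla h|^2-\frac14\int\beta h^2=\int\rho\,\bigl|\nabla(h/\sqrt\rho)\bigr|^2\ge0.$$
By the lower bound in Proposition 7, no small-energy sequence consists of such functions. Hence $\|h\|_2\le C_1\|\nabla h\|_2$ for all of them, with $C_1$ independent of $W$. Apply this to
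$$h=f\cdot\min\left\{1,\frac{\log^+(\rho/2)}{\log(L/2)}\right\}.\qquad∎$$

### Thickening

**Proposition 9.** *Every small-energy sequence satisfies $\liminf\|f_j\|_1^2/v(W_j)>0$.*

*Proof.* The radial function $e^{-3r/5}$ lies in $L^2(\mathbb H)$ and has Rayleigh quotient $9/25<3/8$. Take a suitable multiple of $(e^{-3d(w',w)/5}-\varepsilon)_+$, with $\varepsilon$ small. This is a Lipschitz kernel $\kappa(w',w)\ge0$ of bounded range, with
$$\int\kappa^2\,dw=1,\qquad\int|\nabla_{w'}\kappa|^2\,dw\le\frac38.$$
Put $\kappa_1=\int\kappa\,dw$. These three integrals do not depend on $w'$.

Given $f=f_j$, set
$$\psi(z,w)=f(z)\,\kappa(\phi(z),w),\qquad F=\Bigl(\sum_{\lambda\in\Gamma\backslash\Lambda}(\psi\circ\lambda)^2\Bigr)^{1/2}.$$
The function $\psi$ is $\Gamma$-invariant and compactly supported modulo $\Gamma$. So the sum is locally finite, and $F$ is a compactly supported Lipschitz function on $Y$. Unfolding, and using $F\le\sum|\psi\circ\lambda|$, we get
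$$\|F\|_2=\|f\|_2,\qquad\|F\|_1\le\kappa_1\|f\|_1.\tag{10}$$

By Cauchy–Schwarz, $|\nabla_zF|^2\le\sum|\nabla_z\psi|^2\circ\lambda$ almost everywhere. When $|\nabla_z\psi|^2$ is expanded and integrated in $w$, the cross term vanishes, because $\int\kappa^2dw$ is constant. Since $\phi$ is holomorphic,
$$|\nabla_z\kappa(\phi(z),w)|^2=\beta(z)\,|\nabla_{w'}\kappa|^2(\phi(z),w).$$
Therefore
$$\int_Y|\nabla_zF|^2\le\int_W|\nabla f|^2+\frac38\int_W\beta f^2.$$

By Proposition 7 and $m\ge3$, the right side is at most $\frac18+o(1)$. Then (8) gives $\|F-\Pi F\|_2^2\le\frac23+o(1)$. Since $\|F\|_2=1$, for large $j$ we have
$$\|\Pi F\|_2\ge\tfrac12.\tag{11}$$

In the quadratic case, $\|\Pi F\|_2^2=\|F\|_1^2/v(W)$. So (10) and (11) finish the proof.

In the rational case, write $f=f'+f''$, where $f''=f1_{\{\rho>L\}}$. By Lemma 8 we can fix an absolute constant $L$ such that $\|f''\|_2\le\frac14$ for large $j$. Build $F'$ and $F''$ from $f'$ and $f''$ as above. They still satisfy (10), and $F\le F'+F''$. Since $\Pi$ preserves positivity, (11) gives $\|\Pi F'\|_2\ge\frac14$.

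Let $\Lambda$ act on $\mathbb H\times\Lambda_2$ through its two projections. The quotient is $Z$. A fundamental domain for $\Gamma$ is the product of a fundamental domain for $W$ with $\Lambda_2$. Unfolding therefore gives
$$\int_ZF'(z,w)\,dz\le\int_W|f'(z)|\sum_{\gamma\in\Lambda_2}\kappa(\phi(z),\gamma w)\,dz.$$
Where $\rho(z)\le L$, the point $\phi(z)$ lies over a fixed compact subset of the modular surface. The inner sum is then bounded by an absolute constant $C_2$, uniformly in $w$, even if it is extended over all of $\mathrm{PSL}(2,\mathbb Z)$. Hence
$$\frac1{16}\le\|\Pi F'\|_2^2\le\|\Pi F'\|_\infty\|F'\|_1\le\frac{C_2\kappa_1}{|Z|}\|f\|_1^2.$$
Since $|Z|\gg v(W)$, the proposition follows. ∎

It follows that, for some constant $C$,
$$\|f\|_2^2\le C\|\nabla f\|_2^2+\frac{C}{v(W)}\|f\|_1^2\tag{12}$$
for all $W$ and all compactly supported Lipschitz $f$. Indeed, normalised counterexamples for $C=1,2,\dots$ would form a small-energy sequence contradicting Proposition 9.

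Since $W$ is complete and has finite area, (12) extends by density to all $f$ with $f,\nabla f\in L^2$. Together with (7), this proves (1). Taking $f=1$ in (12) also gives $|W|\asymp v(W)$, which recovers $|V|\asymp n^3$.

## 5. Proofs of Theorems 1 and 2

### Counting eigenvalues

The next lemma uses random thresholding of a spectral embedding, an idea from the literature on higher-order Cheeger inequalities; compare [LOT].

Let $\Omega$ be either a finite-area hyperbolic orbifold with $\mathcal E(f)=\|\nabla f\|_2^2$, or a finite graph with counting measure and $\mathcal E(f)=\sum_{\text{edges }xy}(f(x)-f(y))^2$.

**Lemma 10.** *Suppose that $\|f\|_2^2\le C\mathcal E(f)+C\|f\|_1^2/|\Omega|$ for all $f$. Then there is $c=c(C)>0$ such that the Laplacian has at most $4C^2$ eigenvalues in $[0,c]$.*

*Proof.* Let $\mathcal N$ be a standard Gaussian. Choose $a>0$ with $C\,\mathbb P(\mathcal N>a)\le\frac14$, and put $\mu_i=\mathbb E(\mathcal N-a)_+^i$. Cauchy–Schwarz gives $C\mu_1^2\le\mu_2/4$. Define $c$ by $2C(1+a^2)c=\mu_2/4$.

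Let $\Phi=(f_1,\dots,f_k)$ consist of real orthonormal eigenfunctions with eigenvalues at most $c$. For a standard Gaussian vector $\Xi\in\mathbb R^k$, put
$$h=\bigl(\langle\Xi,\Phi\rangle-a|\Phi|\bigr)_+.$$
Using $\mathcal E(|\Phi|)\le\sum\mathcal E(f_i)$, we have
$$\mathbb E\|h\|_2^2=\mu_2k,\qquad\mathbb E\,\mathcal E(h)\le2(1+a^2)ck.$$

For jointly Gaussian standard variables $\mathcal N,\mathcal N'$ with correlation $t$, the Hermite expansion gives
$$\mathbb E\bigl[(\mathcal N-a)_+(\mathcal N'-a)_+\bigr]\le\mu_1^2+|t|\mu_2.$$
Also $\iint\langle\Phi(x),\Phi(y)\rangle^2=k$. So, by Cauchy–Schwarz,
$$\mathbb E\|h\|_1^2\le\mu_1^2\Bigl(\int|\Phi|\Bigr)^2+\mu_2\iint|\langle\Phi(x),\Phi(y)\rangle|\le|\Omega|\bigl(\mu_1^2k+\mu_2\sqrt k\bigr).$$
Apply the hypothesis to $h$ and take expectations. This gives $k\le k/4+k/4+C\sqrt k$, so $k\le4C^2$. ∎

### End of the proof of Theorem 2

Lemma 10 gives the eigenvalue bound. For gonality we use conformal test functions, in the spirit of [Ko, Ab].

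Let $\varpi:\overline W\to S^2$ be holomorphic of degree $d\ge1$, and let $\mu$ be the push-forward of normalised area. There is an absolute constant $N_0$ such that every spherical ball of radius $2r$ is covered by $N_0$ balls of radius $r$.

Since $\mu$ is absolutely continuous, we can choose $r$ so that the largest mass of an $r$-ball is $\varepsilon=1/(2CN_0)$. Let $o$ be the centre of such a ball, and put
$$f=\min\{1,(2-\operatorname{dist}(o,\varpi(\cdot))/r)_+\}.$$
Conformal invariance gives $\|\nabla f\|_2^2\le4\pi d$. Also $\|f\|_2^2\ge\varepsilon|W|$. The support of $f$ has area at most $N_0\varepsilon|W|$, so $\|f\|_1^2\le N_0\varepsilon|W|\,\|f\|_2^2$.

Now (1) gives $\varepsilon|W|\le8\pi Cd$. Conversely, the gonality is at most $\operatorname{genus}(W)+1\ll|W|$. ∎

### Proof of Theorem 1

We transfer (1) to the graph. Identify $V$ with $\Gamma\backslash\mathrm{PSL}(2,\mathbb Z)$, the set of copies in $W$ of the standard modular fundamental domain $\mathcal F$. Changing the generating set changes $\mathcal E$ by a bounded factor, so left and right conventions do not matter.

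Fix a non-zero, smooth, compactly supported function $\xi\ge0$ on the modular surface with $C\|\nabla\xi\|_2^2\le\frac14\|\xi\|_2^2$. Such a function exists because the area is finite. Write $\xi(z)=\sum_\gamma\theta(\gamma^{-1}z)$, where $0\le\theta\in C_c^\infty(\mathbb H)$ and the sum is over $\mathrm{PSL}(2,\mathbb Z)$. For $h:V\to\mathbb R$, put
$$f(z)=\sum_\gamma h(\Gamma\gamma)\,\theta(\gamma^{-1}z).$$
For $z\in\mathcal F$ we have
$$f(\gamma z)=h(\Gamma\gamma)\xi(z)+\sum_{\gamma'}\bigl(h(\Gamma\gamma\gamma')-h(\Gamma\gamma)\bigr)\theta(\gamma'^{-1}z),$$
and only a fixed finite set of $\gamma'$ contributes. Summing over the tiles gives
$$\|f\|_2\ge\|\xi\|_2\|h\|_2-O\bigl(\sqrt{\mathcal E(h)}\bigr),\qquad\|\nabla f\|_2\le\|\nabla\xi\|_2\|h\|_2+O\bigl(\sqrt{\mathcal E(h)}\bigr).$$
Also $\|f\|_1\le\|\xi\|_1\|h\|_1$. Take square roots in (1), insert these bounds, and absorb the term containing $\nabla\xi$. We obtain
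$$\|h\|_2^2\le C'\mathcal E(h)+\frac{C'}{|V|}\|h\|_1^2,\tag{13}$$
where $C'$ depends only on the generating set.

*Part (1).* Take $h=1_E$ in (13). If $|E|\le|V|/(2C')$, then $|\partial E|\ge|E|/(2C')$.

*Part (2).* Apply Lemma 10 to (13).

*Part (3).* Let $0=\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the normalised Laplacian of a graph. Oveis Gharan and Trevisan [OT] prove that if $\lambda_{k+1}>0$, then the vertices can be partitioned into at most $k$ sets, each inducing a subgraph of conductance $\gg\lambda_{k+1}/k^2$. Our graphs have bounded degree, so part (2) gives part (3). Connected graphs with at most $k$ vertices need no partition.

*Part (4).* By part (1), balls grow by a fixed factor at each step until they contain more than $c|V|$ vertices. This happens by some radius $r=O(\log|V|)$. The $r$-balls centred at every $(2r+1)$st vertex of a geodesic are disjoint, so there are at most $1/c$ of them. Thus the diameter is $O(\log|V|)$. The reverse bound holds because the degree is bounded. Finally, $|V|\asymp n^3$. ∎

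## 6. All strata: proof of Theorem 3

This section is independent of the preceding ones. Now $g\ge2$ is arbitrary. Put $\alpha=1/\bigl((4g-2)(2g-2)!\bigr)$.

**Lemma 11.** *If a hyperbolic element $\gamma\in\mathrm{SL}(2,\mathbb Z)$ fixes a point of $\bar V$, then $|\operatorname{tr}\gamma|\ge n^\alpha$.*

*Proof.* Some origami $X\in V$ has an affine automorphism with derivative $\pm\gamma$. A power $\varphi$ of it, with exponent at most $(2g-2)!$, fixes every zero. Let $\lambda\ge(3+\sqrt5)/2$ be the spectral radius of $D\varphi$. It suffices to prove $n\le\lambda^{4g-2}$.

Let $\mathrm{Per}\subset\mathbb Z^2$ be the lattice of absolute periods, and let $e$ be its index. Then $n=de$, where $d$ is the degree of $X\to\mathbb C/\mathrm{Per}$.

For every cycle $s$ relative to the zeros, $\varphi_*s-s$ is an absolute cycle. Since $X$ is reduced, $(D\varphi-I)\mathbb Z^2\subset\mathrm{Per}$. Hence
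$$e\le|\det(D\varphi-I)|\le\lambda+3\le\lambda^2.$$

Let $P$ again be the span of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. The lattice $P_{\mathbb Z}$ is the pull-back of $H^1(\mathbb C/\mathrm{Per},\mathbb Z)$, so it has a basis with intersection number $d$. Unimodularity gives $\pi_PH^1(X,\mathbb Z)=\frac1dP_{\mathbb Z}$.

Let $q\in\mathbb Z[t]$ be the characteristic polynomial of $\varphi^*$ on $P^\perp$, of degree $2g-2$. The operator $q(\varphi^*)$ is integral and kills $P^\perp$. So it maps $\frac1dP_{\mathbb Z}$ into $P_{\mathbb Z}$, and $d^2$ divides $\det q(\varphi^*|_P)$.

The leading eigenvalue $\pm\lambda$ of $\varphi^*$ on $H^1(X,\mathbb R)$ is simple [Mc1, Theorem 5.3]. Since $\varphi^*$ is symplectic, so is its inverse. The determinant is therefore non-zero. All roots of $q$ have modulus at most $\lambda$, so the determinant has absolute value at most $(2\lambda)^{2(2g-2)}$. Thus $d\le(2\lambda)^{2g-2}\le\lambda^{4g-4}$. ∎

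Assume from now on that $n$ is large, and put $M=\sqrt{n^\alpha-2}$.

**Lemma 12.** *Let $\gamma\in\mathrm{SL}(2,\mathbb Z)\setminus\{\pm I\}$, and let $t$ be a non-zero off-diagonal entry of $\gamma$. Then $\gamma$ fixes at most a proportion $|t|/M$ of $V$, and at most the same proportion of $\bar V$.*

*Proof.* Suppose that $t$ is the lower-left entry; otherwise replace $T$ by $S$ below. If $\gamma$ fixes both $x$ and $T^jx$, with $j\ne0$, then $\gamma^{-1}T^{-j}\gamma T^j$ fixes $x$. This commutator has trace $2+t^2j^2$, so Lemma 11 gives $|tj|\ge M$. Hence the sets $T^j\operatorname{Fix}(\gamma)$, for $0\le j<M/|t|$, are pairwise disjoint. ∎

**The curve.** The cusps of $W$ are the $T$-orbits in $\bar V$. By Lemma 12 applied to $T^w$, there are at most $|\bar V|/M$ cusps of each width $w$. Treating widths below and above $\sqrt M$ separately, the number $e_\infty$ of cusps satisfies
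$$1\le e_\infty\le2|\bar V|/\sqrt M.$$
The numbers $e_2,e_3$ of elliptic points are the numbers of fixed points of $R,U$ on $\bar V$. Each is at most $|\bar V|/M$. Now
$$\operatorname{genus}(W)=1+\frac{|\bar V|}{12}-\frac{e_2}4-\frac{e_3}3-\frac{e_\infty}2.$$
This proves the claims about $|\bar V|$ and $W$, with $\delta=\alpha/4$.

**The generators $T,S$.** As in [JM3], we count short faces. No non-empty cyclically reduced word of length at most five in $T,S$ equals $\pm I$. To see this, use the homomorphism $\mathrm{PSL}(2,\mathbb Z)\to\mathbb Z/6$ with $T\mapsto1$ and $S\mapsto-1$. It forces the two exponent sums of such a word to be equal. Up to rotation and inversion, the remaining words are $TS$, $T^2S^2$, $(TS)^2$ and the commutator. Their traces are $3,6,7,3$.

A minimal-genus embedding is cellular. Its face boundaries do not backtrack, because the graph is 4-regular. By Lemma 12, it has $O(|V|/M)$ faces of length at most five. There are $2|V|$ edges, so there are at most $\frac23|V|$ other faces. Euler's formula gives
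$$-\chi(\mathcal G_{T,S})\ge\tfrac13|V|-O(|V|/M).$$

**The generators $R,U$.** Since $U^3=-I$, the $U$-orbits in $V$ and in $\bar V$ correspond. Contract each $U$-cycle to a vertex, and keep one edge for each two-element $R$-orbit in $\bar V$. The result is a connected minor of $\mathcal G_{R,U}$. By Lemma 12 it has $(\frac13+o(1))|\bar V|$ vertices and $(\frac12+o(1))|\bar V|$ edges, and all but $o(|\bar V|)$ of its vertices are trivalent.

Take a minimal-genus embedding of this minor, and fix $r$. A face of length at most $r$ that meets only trivalent vertices gives a fixed point in $\bar V$ of a word $RU^{\pm1}\cdots RU^{\pm1}$ of bounded length. Such words are non-trivial in $\mathrm{PSL}(2,\mathbb Z)=\mathbb Z/2*\mathbb Z/3$. By Lemma 12, there are therefore $o(|\bar V|)$ faces of length at most $r$.

There are at most $|\bar V|/r$ longer faces. Since $r$ is arbitrary, the total number of faces is $o(|\bar V|)$. Euler's formula, and the fact that genus does not increase on passing to a minor, give
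$$-\chi(\mathcal G_{R,U})\ge\bigl(\tfrac16-o(1)\bigr)|\bar V|.\qquad∎$$
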